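\documentclass[oneside,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cst}{\mathrm{const}}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Space-time fluctuations in the bulk of multilevel Jack processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The multilevel Jack process is a $(2+1)$-dimensional growth model with a parameter $\theta>0$. For $\theta\neq1$ its jump rates are nonlocal and no determinantal formulas are available. We prove, for every $\theta>0$, that the height fluctuations at arbitrary levels and times converge jointly to a single Gaussian free field, which is carried along the characteristics, and that the dynamic exponent equals $2$. The main tool is an explicit coupling that moves one box through the levels of the random interlacing array.
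\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}
Section \ref{s11} explains the problem and its history. The two theorems are stated in Section \ref{s12}.

\subsection{Preface}\label{s11}
A growing two-dimensional surface belongs to the anisotropic KPZ class if its speed is a saddle-shaped function of its slope. Wolf \cite{Wo} predicted that such surfaces fluctuate like the additive stochastic heat equation; see \cite{To} for a survey. The static part of this picture is the Gaussian free field. The dynamic part says that fluctuations travel along characteristics, and that a fluctuation of width $R$ survives for a time of about $R^2$.

Borodin and Ferrari \cite{BF} proved the static part for a push-block dynamics on interlacing arrays. Their determinantal formulas cover \emph{space-like} families of points, in which the level does not increase with time. Characteristics are not space-like. They conjectured that the restriction can be dropped \cite[Conjecture 1.4]{BF}, and suggested that this may hold throughout the class. The dynamic part was established in \cite{BCF,BCT} for Gaussian limits of related models, where the evolution is linear. For the continuum equation, \cite{CET} proves logarithmic superdiffusivity, so the time scale $R^2$ can be expected only up to logarithms.

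The multilevel Jack process of Gorin and Shkolnikov \cite{GS} deforms the model of \cite{BF} by a parameter $\theta=\beta/2$. When $\theta\ne1$ the determinantal formulas are lost, and the rate of a particle depends on two entire levels. Dimitrov and Lolas \cite{DL} found the local dynamics at its edge. For single levels, fixed times and related ensembles, there are central limit theorems \cite{BGG,H1,H2,DK,GH}, rigidity estimates \cite{GuH} and edge limits \cite{GuH,Xu}. These results concern space-like marginals, which do not determine the dynamics.

Here we prove the dynamic part of the picture for every $\theta>0$. The difficulty is to replace the microscopic growth rate by a linear function of the height, which is a Boltzmann--Gibbs principle in the sense of \cite{BR}. We show that deleting a box from one level can be coupled with deleting exactly one box from each higher level. The position of this box is a random walk with explicit, Cauchy-like steps. The errors of the replacement on different levels are orthogonal, and their squared norms decay like $1/k$ after $k$ steps of the walk. This gives the optimal power of $R$.

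Several ideas come from elsewhere. The coupling resembles the probabilistic Robinson--Schensted correspondence of \cite{AF}, which also uses Lagrange interpolation. Bounding covariances through a random walk goes back to \cite{HS}, and Nash's method was applied to walks arising from log-gases in \cite{EY}. Our local laws apply the moment argument of \cite{BMP} to Nekrasov equations of the kind found in \cite{BGG,DK,GH}. The one-level central limit theorem in Section \ref{s53} is due to Huang \cite{H1}; we reprove it in the form that we need.

\subsection{The process $X(t)$ and its height function}\label{s12}
Fix $\theta>0$. A state is an array $X=(\lambda^1\prec\dots\prec\lambda^N)$, where $\lambda^n=(\lambda^n_1\ge\dots\ge\lambda^n_n\ge0)$ has integer entries and $\mu\prec\lambda$ means $\lambda_{i+1}\le\mu_i\le\lambda_i$. We place particles at
\[
x_i^n=\lambda_i^n+\theta(n-i).
\]
At time $0$ all $\lambda_i^n$ vanish. The particle $x_i^n$ is blocked if $i>1$ and $\lambda^n_i=\lambda^{n-1}_{i-1}$. Otherwise it jumps by $+1$ at rate
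\begin{equation}\label{rate}
q_i=\theta\prod_{k\ne i}\frac{x^n_i-x^n_k+1-\theta}{x^n_i-x^n_k}\prod_{j=1}^{n-1}\frac{x^n_i-x^{n-1}_j}{x^n_i-x^{n-1}_j+1-\theta},
\end{equation}
and it pushes along every $x_i^m$ with $m>n$ and $\lambda_i^m=\lambda_i^n$. This is the process of \cite{GS,DL}. The first $n$ levels evolve autonomously, so $N$ only has to exceed the levels under consideration.

Define the height function and its fluctuation by
\[
h(x,n,t)=\#\{i:x_i^n(t)>x\},\qquad H=h-\E h.
\]
The liquid region is the cone
\[
\cD=\{(x,n,t)\in(0,\infty)^3:\ \theta(\sqrt n-\sqrt t)^2<x<\theta(\sqrt n+\sqrt t)^2\}.
\]
On $\cD$ let $\Omega(x,n,t)$ be the solution in the upper half-plane $\mathbb H$ of
\begin{equation}\label{Omega}
x=\theta(1-\Omega)(t-n/\Omega).
\end{equation}
The level sets of $\Omega$ are the rays from the origin. They are the characteristics.

\begin{theorem}\label{T1}
Let $\theta>0$. For $1\le j\le k$ let $\nu_j,\tau_j>0$ be arbitrary, let $\Omega_j(u)=\Omega(u,\nu_j,\tau_j)$, and let $\psi_j$ be smooth with compact support in $\{u:(u,\nu_j,\tau_j)\in\cD\}$. As $L\to\infty$, the variables
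\[
\int\psi_j(u)\,H(uL,\lfloor\nu_jL\rfloor,\tau_jL)\,du,\qquad 1\le j\le k,
\]
converge jointly in law to a centered Gaussian vector with covariance
\begin{equation}\label{GFF}
\frac1{2\pi^2\theta}\iint\psi_i(u)\psi_j(u')\log\left|\frac{\Omega_i(u)-\overline{\Omega_j(u')}}{\Omega_i(u)-\Omega_j(u')}\right|du\,du'.
\end{equation}
\end{theorem}

\begin{remark}
The limit is the pullback under $\Omega$ of one Gaussian free field on $\mathbb H$. This is the statement conjectured in \cite{BF}, for all $\theta$ and for smooth test functions. We do not treat moments of the height at single points, which is how the conjecture is phrased there.
\end{remark}

The second theorem follows a fluctuation of width $R$ along a characteristic. For $f\in C_c^\infty(\mathbb R^2)$ and $(x_0,n_0,t_0)\in\cD$ put
\begin{equation}\label{Y}
\psi_t(x,n)=\Big(\frac{t_0}{tR}\Big)^2f\Big(\frac{t_0x/t-x_0}R,\frac{t_0n/t-n_0}R\Big),\qquad Y_t=\sum_n\int\psi_t(x,n)H(x,n,t)\,dx.
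\end{equation}

\begin{theorem}\label{T2}
Fix $\theta,\delta,\eps,C_0>0$, a compact set $\mathcal K\subset\cD$ and $f\in C_c^\infty(\mathbb R^2)$. The following hold for all large $L$, whenever $(x_0,n_0,t_0)\in L\mathcal K$, $L^\delta\le R\le L^{1-\delta}$ and $t_1=t_0+T$ with $0<T\le C_0L$.
\begin{enumerate}
\item[(a)] $\E(Y_{t_1}-Y_{t_0})^2\le L^\eps\min(1,T/R^2)$.
\item[(b)] If $f\ge0$ and $f\not\equiv0$, then $\E\Var(Y_{t_1}\mid X(t_0))\ge L^{-\eps}\min(1,T/R^2)$.
\item[(c)] If $\int f=0$ and $T\ge R^2$, then every function $F$ of $X(t_1)$ with $\E F^2\le1$ satisfies
\[
\frac1T\int_{t_0}^{t_1}|\E[FY_t]|\,dt\le L^\eps\big((R^2/T)^{1/4}+R^{-1/2}\big).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
By (a), a fluctuation is transported unchanged for times well below $R^2$. By (b), the bound in (a) is sharp up to $L^{o(1)}$. By (c), on average over the starting time, a fluctuation is forgotten after times well above $R^2$. Thus the dynamic exponent is $2$. Logarithmic corrections are not resolved.
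\end{remark}

\subsection{Outline and conventions}
Section \ref{s2} contains the exact identities. Section \ref{s3} proves Theorem \ref{T2}(a) and Theorem \ref{T1}, and Section \ref{s4} proves the rest of Theorem \ref{T2}. The static estimates are stated in Section \ref{s31} and proved in Section \ref{s5}.

We take $L$ to be an integer and $N$ a fixed large multiple of $L$. We write $a\lesssim b$ if $a\le C_\eps L^\eps b$ for every $\eps>0$, and $a\asymp b$ if $a/b$ is bounded above and below by positive constants. We write $F=O_*(a)$ if $\|F\|_p\lesssim a$ for every $p<\infty$, where $\|\cdot\|_p$ is the $L^p(\PP)$ norm. The symbol $\cst$ denotes any deterministic quantity.

The factors in \eqref{rate} are $1+O(|i-k|^{-1})$ and $1+O((1+|i-j|)^{-1})$, so all rates are at most $CN^C$. The variables that we estimate are bounded by polynomials in $L$ and $|\lambda^N|=\sum_i\lambda_i^N$, which is Poisson with mean $\theta Nt$. Events of probability $O(L^{-p})$ for every $p$, which we call \emph{negligible}, can therefore be discarded in moment bounds.

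\section{A coupling for multilevel Jack measures}\label{s2}

\subsection{General definitions}
Fix $t>0$ and a level $n$. Write $(\mu,\lambda)=(\lambda^{n-1},\lambda^n)$, $y_j=x_j^{n-1}$ and $x_i=x_i^n$, so that $x_{j+1}\le y_j\le x_j-\theta$. We use the following facts from \cite[Section 2]{GS} and \cite[Section 2]{DL}, written in our coordinates. At time $t$ the sequence $\lambda^1,\lambda^2,\dots$ is a Markov chain, with marginals
\begin{align}
\PP(\lambda)&\propto\prod_{i<k}\frac{\Gamma(x_i-x_k+1)\Gamma(x_i-x_k+\theta)}{\Gamma(x_i-x_k)\Gamma(x_i-x_k+1-\theta)}\prod_i\frac{(\theta t)^{x_i}}{\Gamma(x_i+1)},\label{one}\\
\PP(\mu,\lambda)&\propto\prod_{i<k}(x_i-x_k)\prod_{j<l}(y_j-y_l)\prod_i\frac{(\theta t)^{x_i}}{\Gamma(x_i+1)}\notag\\
&\qquad\times\prod_{i\le j}\frac{\Gamma(x_i-y_j)}{\Gamma(x_i-y_j+1-\theta)}\prod_{i>j}\frac{\Gamma(y_j-x_i+\theta)}{\Gamma(y_j-x_i+1)}.\label{two}
\end{align}
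Also, $t\mapsto\lambda^n(t)$ is a Markov process in which $x_i$ jumps at the rate $r_i$ defined next.

Let $A_n(z)=\prod_i(z-x_i^n)$, $A=A_n$ and $B=A_{n-1}$. Define
\begin{gather*}
r_i=\frac{A(x_i+\theta)}{A'(x_i)},\qquad d_i=-\frac{x_iA(x_i-\theta)}{\theta A'(x_i)},\qquad w_i=\frac{B(x_i)}{A'(x_i)},\qquad v_i=\frac{x_iB(x_i-\theta)}{A'(x_i)},\\
\tilde b_j=-\frac{A(y_j+\theta)}{B'(y_j)},\qquad b_j=-\frac{A(y_j)}{B'(y_j)}.
\end{gather*}
All are nonnegative. The weights $r_i$ and $d_i$ are positive exactly when $\lambda+e_i$ and $\lambda-e_i$, respectively, are partitions. The weights $w_i,v_i,\tilde b_j,b_j$ are positive exactly when the moves $\lambda+e_i$, $\lambda-e_i$, $\mu+e_j$, $\mu-e_j$, respectively, give an interlacing pair of partitions. Taking ratios in \eqref{one} and \eqref{two} gives
\begin{align}
\PP(\lambda+e_i)\,d_i(\lambda+e_i)&=t\,\PP(\lambda)\,r_i,\label{b1}\\
\PP(\mu,\lambda+e_i)\,d_i(\lambda+e_i)&=t\,\PP(\mu,\lambda)\,q_i,\label{b2}\\
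\PP(\mu,\lambda+e_i)\,v_i(\mu,\lambda+e_i)&=\theta t\,\PP(\mu,\lambda)\,w_i,\label{b3}\\
\PP(\mu+e_j,\lambda)\,b_j(\mu+e_j,\lambda)&=\PP(\mu,\lambda)\,\tilde b_j.\label{b4}
\end{align}
Put
\[
\rho_z(x)=\frac1{z-x},\qquad G=\frac{A(z+\theta)}{A(z)},\qquad K_n=\frac{A_n(z-\theta)}{A_n(z)},\qquad Z=\frac{B(z)}{A(z)}.
\]
We regard weights as measures, so that $d(\phi)=\sum_id_i\phi(x_i)$. Partial fractions give
\begin{equation}\label{pf}
r(\rho_z)=G-1,\quad\theta d(\rho_z)=z-\theta n-zK_n,\quad w(\rho_z)=Z,\quad v(\rho_z)=zK_{n-1}Z-1.
\end{equation}
In particular $\sum r_i=\theta n$ and $\sum d_i=|\lambda|$.

Let $\nabla_iF=F(\lambda)-F(\lambda-e_i)$. For a family of functions $f_i(\mu,\lambda)$ define
\[
S_n(f)=\sum_iv_if_i(\mu,\lambda)-\theta t\sum_iw_if_i(\mu,\lambda+e_i).
\]
If $f$ is a function on $\mathbb R$, we take $f_i=f(x_i)$. By \eqref{b3},
\begin{equation}\label{stein}
\E[F\,S_n(f)\mid\mu]=\E\Big[\sum_iv_if_i\nabla_iF\Bigm|\mu\Big].
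\end{equation}
In particular, the $S_n(f)$ are martingale differences in $n$.

\subsection{Two row identities}

\begin{lemma}\label{mom}
Let $\chi_i(z)=G-1-(\theta n+1)Z+G\rho_{z+\theta}(x_i)$. For real numbers $c_i$,
\[
\E[nv_i\mid\lambda]=d_i,\qquad\E[v_i\chi_i(z)\mid\lambda]=0,\qquad\E\Big[\Big(\sum_i(d_i-nv_i)c_i\Big)^2\Bigm|\lambda\Big]\le\frac1\theta\sum_ix_id_ic_i^2.
\]
\end{lemma}

\begin{proof}
Since $B(z)/(z-y_j)$ does not depend on $y_j$, \eqref{b4} and partial fractions give
\[
\E\Big[\sum_j\tilde b_j\frac{B(z)}{z-y_j}\big(F(\mu+e_j)-F(\mu)\big)\Bigm|\lambda\Big]=\E\big[F(\mu)\big(A(z+\theta)-A(z)-\theta nB(z)\big)\bigm|\lambda\big].
\]
With $F=1$ we find that $\bar B(z):=\E[B(z)\mid\lambda]$ equals $(A(z+\theta)-A(z))/(\theta n)$. At $z=x_i-\theta$ this is the first claim. With $F=B(z')$ we find
\[
(\theta n+1)\E[B(z)B(z')\mid\lambda]=\theta n\bar B(z)\bar B(z')+\frac{A(z+\theta)\bar B(z')-A(z'+\theta)\bar B(z)}{z-z'}.
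\]
At $z'=x_i-\theta$ this is the second claim. Letting also $z\to x_k-\theta$ gives
\[
(\theta n+1)\E[n^2v_iv_k\mid\lambda]=\theta n\,d_id_k+\delta_{ik}\,nx_id_i,
\]
which implies the third.
\end{proof}

The coupling is given by the matrix
\[
\pi(j,i)=x_i\prod_{l\ne j}\frac{x_i-\theta-y_l}{y_j-y_l}\prod_{k\ne i}\frac{y_j-x_k}{x_i-x_k},\qquad 1\le j<n,\quad1\le i\le n.
\]

\begin{proposition}\label{coup}
We have $\pi(j,i)\ge0$, with strict inequality exactly when $\mu-e_j\prec\lambda-e_i$ is a pair of partitions. Moreover,
\begin{equation}\label{sums}
\sum_i\pi(j,i)=d_j(\mu),\qquad\sum_j\pi(j,i)=d_i(\lambda)-v_i,\qquad(x_i-y_j)(x_i-y_j-\theta)\pi(j,i)=v_ib_j.
\end{equation}
Suppose $d_j(\mu)>0$. If $\lambda$ is sampled from $\PP(\cdot\mid\mu)$, and then $i$ with probability $M_n(j,i)=\pi(j,i)/d_j(\mu)$, then $\lambda-e_i$ has law $\PP(\cdot\mid\mu-e_j)$.
\end{proposition}

\begin{proof}
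By interlacing, the number of negative terms in the numerators and denominators is $2i+2j-4$, which is even. The product vanishes exactly when $x_i=0$, or $\lambda_i=\mu_i$ with $j\ne i$, or $\mu_j=\lambda_{j+1}$ with $i\ne j+1$. This proves the first sentence.

Write $A_{(i)}=A/(z-x_i)$ and $B_{(j)}=B/(z-y_j)$. For the row sum, interpolate $zB_{(j)}(z-\theta)$ at the nodes $x_i$ and evaluate at $y_j$. For the column sum, interpolate $A_{(i)}-B$, which has degree at most $n-2$, at the nodes $y_j$ and evaluate at $x_i-\theta$. The third identity follows from the definitions.

By \eqref{two}, the value of $\PP\cdot\pi(j,i)$ at the pair $(\mu+e_j,\lambda+e_i)$ equals
\[
\theta t\,\PP(\mu,\lambda)\prod_{l\ne j}\frac{x_i-y_l}{y_j-y_l}\prod_{k\ne i}\frac{y_j+\theta-x_k}{x_i-x_k},
\]
and this expression vanishes if that pair does not interlace. Sum over $i$ by interpolating $B_{(j)}$ at the nodes $x_i$ and evaluating at $y_j+\theta$. The sum is $t\,\PP(\mu,\lambda)r_j(\mu)$, which equals $\PP(\mu+e_j)d_j(\mu+e_j)\PP(\lambda\mid\mu)$ by \eqref{b1}. This is the last claim, with $\mu+e_j$ in place of $\mu$.
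\end{proof}

For a complex measure $\kappa$ on $\{i:d_i(\lambda^n)>0\}$ put $\|\kappa\|^2=\sum_i|\kappa(i)|^2/d_i$. Let $M_{m,n}=M_{m+1}\cdots M_n$. This matrix depends only on levels $m,\dots,n$. By \eqref{sums} and the Cauchy--Schwarz inequality,
\begin{equation}\label{contr}
\|\kappa M_{m,n}\|\le\|\kappa\|.
\end{equation}

\subsection{Multilevel estimates}
For a function $g$ of the state, of polynomial growth, define
\[
D_t(g)=\E\sum_{\text{jumps from }X(t)}(\text{rate})\,|\text{increment of }g|^2,\qquad\|W\|_{-1}=\sup_g\frac{|\E[gW]|}{D_t(g)^{1/2}},
\]
where expectations are taken at time $t$. If $g_t=\E[F(X(t_1))\mid X(t)]$, then $g_t(X(t))$ is a martingale, and so
\begin{equation}\label{energy}
\int_{t_0}^{t_1}D_t(g_t)\,dt=\E\Var(F\mid X(t_0)).
\end{equation}
The bound of Kipnis and Varadhan \cite{KV} does not require stationarity.

\begin{lemma}\label{KV}
For real functions $W_t$ of polynomial growth,
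\[
\E\Big(\int_{t_0}^{t_1}W_t(X(t))\,dt\Big)^2\le4\int_{t_0}^{t_1}\|W_t\|_{-1}^2\,dt.
\]
\end{lemma}

\begin{proof}
Call the left side $I$, and let $g_t=\E[\int_t^{t_1}W_s\,ds\mid X(t)]$. The martingale $\int_{t_0}^tW_s\,ds+g_t$ shows that $\int D_t(g_t)\,dt\le I$. Hence $I=2\int\E[W_tg_t]\,dt\le2(I\int\|W_t\|_{-1}^2\,dt)^{1/2}$.
\end{proof}

Let $X^n=(\lambda^1,\dots,\lambda^n)$. If $d_i(\lambda^n)>0$, let $X^n\ominus i$ be the array obtained by lowering by one all the $\lambda_i^m$, $m\le n$, that equal $\lambda_i^n$. The jumps of the first $n$ levels that move level $n$ are exactly the transitions $X^n\ominus i\to X^n$. The rate $q$ of such a transition satisfies
\begin{equation}\label{top}
t\,q\,\PP(X^n\ominus i)=d_i(\lambda^n)\,\PP(X^n).
\end{equation}
If the jump starts on level $n$, this is \eqref{b2}. Otherwise $\lambda_i=\mu_i$. Then $\pi(i,i)=d_i(\lambda)$ by the column sum, and the coupling from $\mu$ to $\mu-e_i$ can produce $\lambda-e_i$ only from $\lambda$. Thus $d_i(\lambda)\PP(\lambda\mid\mu)=d_i(\mu)\PP(\lambda-e_i\mid\mu-e_i)$, and \eqref{top} follows by induction on $n$.

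Let $V_i^n$ be the total rate at which $x_i^n$ moves, pushes included.

\begin{proposition}\label{flow}
For each level $n$ take a function $\phi_n$ on $\mathbb R$ and a family $f^n_i(\mu,\lambda)$. Put $a_n(i)=d_i\phi_n(x_i)+v_if_i^n$ and
\[
W=\sum_n\Big(d(\phi_n)-t\sum_iV_i^n\phi_n(x_i^n+1)+S_n(f^n)\Big).
\]
Then
\[
\|W\|_{-1}^2\le t\sum_{n=1}^N\E\Big\|\sum_{m\le n}a_mM_{m,n}\Big\|^2.
\]
\end{proposition}

\begin{proof}
Given $g$, let $g_n(X^n)=\E[g\mid X^n]$ and $\varphi_n(i)=g_n(X^n)-g_n(X^n\ominus i)$. If $v_i>0$, then $X^n\ominus i=(X^{n-1},\lambda-e_i)$. So \eqref{top} and \eqref{stein} give $\E[gW]=\sum_n\E\,a_n(\varphi_n)$.

For $n<N$ write now $(\mu,\lambda)=(\lambda^n,\lambda^{n+1})$. Proposition \ref{coup} gives
\begin{gather*}
\varphi_n(j)=\E\Big[\sum_iM_{n+1}(j,i)\big(\varphi_{n+1}(i)+\Delta_n(j,i)\big)\Bigm|X^n\Big],\\
\Delta_n(j,i)=g_{n+1}(X^{n+1}\ominus i)-g_{n+1}(X^n\ominus j,\lambda-e_i).
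\end{gather*}
Suppose $\pi(j,i)>0$. If $\lambda_i=\mu_i$, then $j=i$ and $\Delta_n=0$. Otherwise $X^{n+1}\ominus i=(X^n,\lambda-e_i)$. In that case $\Delta_n$ is the increment of $g_{n+1}$ under a jump from $X'=(X^n\ominus j,\lambda-e_i)$ whose highest moved level is $n$.

By Proposition \ref{coup} and \eqref{top}, the measure $\PP(X^{n+1})\pi(j,i)$ gives this jump the total weight $t\,q\,\PP(X')$, where $q$ is its rate. The jump does not change $\lambda^{n+1}$, so it does not change the conditional law of the higher levels. Let $D^{(n)}$ be the part of $D_t(g)$ that comes from jumps whose highest moved level is $n$. Jensen's inequality and \eqref{top} give
\[
\E\sum_{j,i}\pi(j,i)|\Delta_n(j,i)|^2\le tD^{(n)},\qquad\E\sum_id_i|\varphi_N(i)|^2=tD^{(N)}.
\]
Let $\kappa_n=\sum_{m\le n}a_mM_{m,n}$. Since $a_n=\kappa_n-\kappa_{n-1}M_n$, summation by parts gives
\[
\E[gW]=\E\,\kappa_N(\varphi_N)+\sum_{n<N}\E\sum_{j,i}\kappa_n(j)M_{n+1}(j,i)\Delta_n(j,i).
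\]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{Transport along characteristics}\label{s3}

\subsection{Preliminaries for Theorems \ref{T1} and \ref{T2}}\label{s31}
For $z\in\mathbb H$ define $\Omega\in\mathbb H$ by \eqref{Omega} with $z$ in place of $x$. Put $\zeta=1-\Omega$ and $\eta=\Im z$. Thus
\begin{equation}\label{zeta}
z/\zeta-\theta t=-\theta n/\Omega.
\end{equation}
Everything extends to the lower half-plane by conjugation. A point is in the \emph{bulk} if $(x,n,t)/L$ lies in a fixed compact subset of $\cD$. We call $z$ \emph{admissible} if $(z,n,t)/L$ lies in a fixed compact subset of $\cD\cup(\mathbb H\times(0,\infty)\times[0,\infty))$. Then $\Omega$ stays in a compact subset of $\mathbb H$ and varies on the scale $L$. We enlarge these compact sets when needed. Let
\[
s_n=A_n'/A_n,\qquad U_n=\log A_n-\E\log A_n,\qquad 1+\xi=\frac{A(z)}{zB(z-\theta)-\theta tB(z)},
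\]
where $\log A_n$ is the sum of the principal logarithms of its factors. The next three statements are proved in Section \ref{s5}.

\begin{proposition}\label{LL}
For admissible $z$ we have $\|\theta s_n-\log\zeta\|_p\le C_p/\eta$. If also $\eta\ge L^\delta$ for a fixed $\delta>0$, then
\[
G=\zeta+O_*(\eta^{-1}),\quad K_n=\zeta^{-1}+O_*(\eta^{-1}),\quad\xi=O_*(\eta^{-1/2}),\quad S_n(\rho_z)=O_*(\eta^{-1/2}).
\]
In particular $\theta nZ=-\Omega/(1+\xi)+O_*(\eta^{-1})$.
\end{proposition}

By Cauchy's formula, each derivative in $z$ of these error terms gains a factor $\eta^{-1}$.

\begin{proposition}\label{CLT}
If $\Re z$ is in the bulk and $0<\eta\le L$, then $\|U_n(z)\|_2\le C\log(2L/\eta)$. Theorem \ref{T1} holds when all $\nu_j=1$.
\end{proposition}

\begin{lemma}\label{reg}
Fix a small $\eps>0$ and a time $t\asymp L$. On an event $\cE$ with negligible complement, the following hold for all points $E,x_i,y_j$ in the bulk.
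\begin{enumerate}
\item For $L^\eps\le r\le L$ and $I=[E-r,E+r]$ we have $d(I)\asymp b(I)\asymp Lv(I)\asymp Lr$, and $\sum_{x_i\notin I}v_i(x_i-E)^{-2}\le C/r$.
\item If $v_i>0$, then $d_i\le L^{1+3\eps}v_i$. If $b_j>0$, then $L^{-3\eps}b_j\le d_j(\mu)\le L^{3\eps}b_j$.
\item A jump that moves $x_i$ moves at most $CL^{2\eps}$ particles.
\end{enumerate}
\end{lemma}

On $\cE$, for $y_j$ in the bulk, \eqref{sums} and Lemma \ref{reg} give
\begin{equation}\label{step}
M_n(j,i)\le\frac{CL^{3\eps}v_i}{(x_i-y_j)^2}\ \text{ if }|x_i-y_j|\ge2\theta,\qquad\sum_iM_n(j,i)\min(|x_i-y_j|,L)\le L^{4\eps}.
\end{equation}

We also use the Helffer--Sj\"ostrand formula. Let $\phi$ be supported on a bulk interval of length $O(R)$, with $|\phi^{(k)}|\le C_kR^{-2-k}$. An almost analytic extension $\tilde\phi$ gives a measure $\omega=-\pi^{-1}\bar\partial\tilde\phi\,d^2z$ on $\operatorname{supp}\phi\times[-R,R]$ such that
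\begin{equation}\label{HS}
\phi(x)=\int\rho_z(x)\,\omega(dz),\qquad|\omega(dz)|\le CR^{-3}(|\eta|/R)^\Lambda d^2z,
\end{equation}
with $\Lambda$ as large as we wish. Since $R\ge L^\delta$, the strip $|\eta|<\sqrt R$ contributes an arbitrarily small power of $L$ in what follows, and we drop it when convenient. From $\int_0^\infty\rho_z(x)h(x,n,t)\,dx=n\log z-\log A_n(z)$ we get
\begin{equation}\label{HU}
\int\phi(x)H(x,n,t)\,dx=-\int U_n\,d\omega,\qquad\Big\|\int\phi(x)H(x,n,t)\,dx\Big\|_2\lesssim R^{-1}.
\end{equation}

\subsection{Spreading of the marked box}

\begin{lemma}\label{nash}
Let $I$ be a bulk interval on level $m$ with $|I|\ge1$. Let $\Re z$ be in the bulk on level $m$, with $L^\delta\le\eta\le L$. For $m\le n\le N$,
\[
\E\sum_{x_i^m\in I}d_i\|M_{m,n}(i,\cdot)\|^2\lesssim\frac{|I|}{n-m+1},\qquad\E\big\|(v|\rho_z|)M_{m,n}\big\|^2\lesssim\frac1{L(n-m+1)}.
\]
\end{lemma}

\begin{proof}
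By Lemma \ref{mom},
\begin{equation}\label{v2}
\E[v_i^2\mid\lambda]\le d_i(d_i+x_i/\theta)/n^2.
\end{equation}
So $\Xi=L^{-1}\sum_{n=m}^N\|v^n\|^2$ has bounded mean, where $v^n$ is the measure $v$ on level $n$.

Let $E$ be in the bulk, $J_0=[E-cL,E+cL]$ and $J=[E-2cL,E+2cL]$, with $c$ small. Let $\kappa\ge0$ be a measure on level $m$, supported in $J_0$, with total mass $|\kappa|$. We claim that on $\cE$
\begin{equation}\label{claim}
\|\kappa M_{m,m+k}\|^2\le\frac{L^{C\eps}}{k+1}\Big(\|\kappa\|^2+(1+\Xi)\frac{|\kappa|^2}L\Big),
\end{equation}
with $C$ independent of $\eps$. By \eqref{contr} we may assume $k\le L^{1-6\eps}$. Consider the walk with transition matrices $M_{m+1},M_{m+2},\dots$. Call a step \emph{bad} if it is longer than $\ell=L^{1-\eps}$ or leaves $J$. We split $\kappa M_{m,m+k}$ into three parts.

\emph{The first bad step is long.} By \eqref{step}, the mass that arrives in this way on level $n$ is at most $CL^{3\eps}\ell^{-2}|\kappa|v^n$ pointwise. By \eqref{contr} and the triangle inequality, this part has norm at most $CL^{5\eps-1}|\kappa|\,\Xi^{1/2}$.

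\emph{The first bad step is short.} By \eqref{step}, the expectation of $e^{|\text{step}|/\ell}$ over short steps is at most $1+2L^{4\eps}/\ell$. So from any starting point in $J_0$ this case has probability at most $Ce^{-cL^\eps}$. By the Cauchy--Schwarz inequality and \eqref{sums}, this part has squared norm at most $Ce^{-cL^\eps}\|\kappa\|^2$.

\emph{There is no bad step.} Let $\kappa'$ and $\kappa''$ be this part on two consecutive levels $\mu$ and $\lambda$. Put $p_j=\kappa'(j)/d_j(\mu)$ and $p_i'=\kappa''(i)/d_i(\lambda)$. Expanding the square and using \eqref{sums} gives
\[
\Delta:=\sum_{(j,i)\text{ not bad}}\pi(j,i)(p_j-p_i')^2\le\|\kappa'\|^2-\|\kappa''\|^2,
\]
where the sum is over $y_j\in J$. Partition $J$ into intervals $I'$ with lengths in $[r,2r]$, where $2L^\eps\le r\le\ell/2$. Let $\Delta_{I'}$ be the part of $\Delta$ with $y_j,x_i\in I'$, and let $\bar p$ be the $b$-average of $p$ over $I'$. Within $I'$ we have $v_ib_j\le Cr^2\pi(j,i)$, so
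\[
v(I')\sum_{I'}b_j(p_j-\bar p)^2+b(I')\sum_{I'}v_i(p_i'-\bar p)^2=\sum_{I'\times I'}v_ib_j(p_j-p_i')^2\le Cr^2\Delta_{I'}.
\]
Lemma \ref{reg} gives $\bar p\le CL^{3\eps}\kappa'(I')/(Lr)$. Summing over $I'$,
\[
\sum_jb_jp_j^2+L\sum_iv_i{p_i'}^2\le Cr\Delta+CL^{6\eps}|\kappa|^2/(Lr).
\]
If $b_j>0$, then $d_j(\mu)\le L^{3\eps}b_j$. If $b_j=0<d_j(\mu)$, then $x_{j+1}=y_j$ and $v_{j+1}>0$. In that case $d_j(\mu)=\pi(j,j+1)\le d_{j+1}(\lambda)\le L^{1+3\eps}v_{j+1}$, and we use $p_j^2\le2(p_j-p'_{j+1})^2+2{p'_{j+1}}^2$. This gives the Nash inequality
\[
\|\kappa'\|^2\le L^{10\eps}\Big(r\big(\|\kappa'\|^2-\|\kappa''\|^2\big)+\frac{|\kappa|^2}{Lr}\Big).
\]
If $k\ge2L^{12\eps}$, iterate it $k$ times with $r=kL^{-11\eps}$. The final squared norm is at most $L^{21\eps}|\kappa|^2/(Lk)+e^{-L^\eps}\|\kappa\|^2$. For smaller $k$, \eqref{contr} suffices. This proves \eqref{claim}.

For the first assertion take $\kappa=d_i\delta_i$. On $\cE$ we have $d_i\le CL^{1+\eps}$, and $I$ contains $O(|I|)$ particles. For the second take $E=\Re z$. The restriction of $v|\rho_z|$ to $J_0$ has mass $\lesssim1$ on $\cE$. Its expected squared norm is $\lesssim1/L$, by \eqref{v2} and Lemma \ref{reg}(1). The rest of $v|\rho_z|$ has expected squared norm $O(L^{-2})$ by \eqref{v2}, and we apply \eqref{contr} to it.
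\end{proof}

Together with Proposition \ref{flow}, the lemma gives, for the same $z$,
\begin{equation}\label{Sminus}
\|S_m(\rho_z)\|_{-1}\lesssim1.
\end{equation}

\subsection{Two row analysis}
We write $\mathfrak m(a)$ for any function of $(\mu,\lambda)$ that is $O_*(a)$ and has conditional mean zero given $\mu$. Such terms are orthogonal for different $n$.

\begin{lemma}\label{lin}
Let $\Re z$ be in the bulk and $L^\delta\le\eta\le L$. Put $f^z_i=\rho_z(x_i)(1-\chi_i(z)/(2\Omega))$ and $\sigma=\theta(1-t\Omega/n)$. Then
\begin{align}
\frac{d(\rho_z)}n-S_n(f^z)&=\frac zns_n+\log A_n-\log A_{n-1}+\cst+\mathfrak m(\eta^{-3/2})+O_*(\eta^{-2}),\label{lin1}\\
U_n(z)&=U_{n-1}(z-\sigma)-S_n(\rho_z)+\mathfrak m(\eta^{-1})+O_*(\eta^{-2}).\label{lin2}
\end{align}
Also $\max_i|\chi_i(z)|=O_*(\eta^{-1/2})$.
\end{lemma}

\begin{proof}
\emph{Step 1.} We have $\nabla_i\xi=-(1+\xi)\rho_z(x_i)$, and \eqref{pf} gives $S_n(\nabla\xi)=\xi$. So $\xi$ and its $z$-derivative $\xi'$ have conditional mean zero given $\mu$. Let
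\[
\gamma=\frac{zK_{n-1}}{zK_{n-1}-\theta t}=\cst+O_*(\eta^{-1}),
\]
which depends only on $\mu$. Differentiating $v(\rho_z)=\gamma/(1+\xi)-1$ gives
\[
\sum_iv_i(\nabla_i\xi)^2=\gamma\xi'-\gamma'(1+\xi)=\cst+O_*(\eta^{-3/2}).
\]
Also $\sum_iv_i|\nabla_i\xi|^3=O_*(\eta^{-2})$. Apply \eqref{stein} with $f=\nabla\xi$, first to $F=\xi$ and then to $F=\xi^2$. We get $\E[\xi^2\mid\mu]=-\gamma'$ and $\E[\xi^3\mid\mu]=O_*(\eta^{-2})$. Hence
\begin{equation}\label{st1}
\E[\log(1+\xi)\mid\mu]=\cst+O_*(\eta^{-2}).
\end{equation}

\emph{Step 2.} By \eqref{pf},
\begin{equation}\label{Srho}
S_n(\rho_z)=\frac1{1+\xi}-1+\theta t\big(Z(z)-Z(z-1)\big)=-\xi+\xi^2+\cst+O_*(\eta^{-3/2}),
\end{equation}
where the constant is $O(1/L)$. Let $\chi^\circ=G-1-(\theta n+1)Z$. Then $\chi^\circ=-\Omega\xi+O_*(\eta^{-1})$, which gives the bound on $\chi_i$.

Replacing $\lambda$ by $\lambda+e_i$ multiplies $Z$ by $1+\rho_z(x_i+1)$ and $G$ by $1+O(|\rho_z(x_i)|^2)$. Therefore
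\[
S_n(\chi\rho_z)=\chi^\circ S_n(\rho_z)+\frac G\theta S_n(\rho_z-\rho_{z+\theta})-\theta t(\theta n+1)Z(z)Z'(z-1)+O_*(\eta^{-2}).
\]
The first term is $\Omega\xi^2+O_*(\eta^{-3/2})$, and the next two are $\cst+O_*(\eta^{-3/2})$. It follows that $S_n(f^z)=-\log(1+\xi)+\cst+O_*(\eta^{-3/2})$. Subtract conditional means here and in \eqref{Srho}, and use \eqref{st1}. Up to $\cst+O_*(\eta^{-2})$, we obtain
\begin{equation}\label{st2}
\log(1+\xi)=-S_n(f^z)+\mathfrak m(\eta^{-3/2})=-S_n(\rho_z)+\mathfrak m(\eta^{-1}).
\end{equation}

\emph{Step 3.} We have $K_n=\exp(-\int_0^\theta s_n(z-u)\,du)=\cst-\theta s_n/\zeta+O_*(\eta^{-2})$. By \eqref{zeta}, $\sigma=-z\Omega/(n\zeta)$. Up to $\cst+O_*(\eta^{-2})$, this gives $d(\rho_z)/n=zs_n/(n\zeta)$ and
\begin{equation}\label{st3}
\log A_n-\log A_{n-1}=\log(1+\xi)+\log(zK_{n-1}-\theta t)=\log(1+\xi)-\sigma s_{n-1}.
\end{equation}
Differentiating the first, exact, equality gives $s_n-s_{n-1}=\xi'+\cst+O_*(\eta^{-2})$, and $\xi'=\mathfrak m(\eta^{-3/2})$. Since $z/(n\zeta)+\sigma=z/n$, \eqref{lin1} follows from \eqref{st2} and \eqref{st3}. For \eqref{lin2}, center \eqref{st3} and use $U_{n-1}(z-\sigma)=U_{n-1}(z)-\sigma U'_{n-1}(z)+O_*(\eta^{-2})$.
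\end{proof}

\subsection{Proof of Theorem \ref{T2}(a)}\label{s34}
By \eqref{HU}, $\|Y_t\|_2\lesssim1$, so we may assume $T\le R^2$. Put $\phi_n(x)=\int_{x-1}^x\psi_t(u,n)\,du$, and let $\omega_n$ be its measure in \eqref{HS}. Up to a deterministic function of $t$, the process $Y_t$ is a martingale plus the time integral of
\[
Q_t=\sum_{n,i}V_i^n\phi_n(x_i^n+1)+\sum_n\int\partial_t\psi_t\,h\,dx.
\]
By Lemma \ref{reg} and \eqref{top}, the variance of the martingale grows at the rate
\[
D_t(Y_t)\lesssim\E\sum_{n,i}V_i^n\phi_n(x_i^n+1)^2+L^{-2}=t^{-1}\sum_n\E\,d(\phi_n^2)+L^{-2}\lesssim R^{-2}.
\]

\emph{Replacement of the rates.} Define
\begin{gather*}
c_i^n=\int_{|\eta|\ge\sqrt R}\frac{\chi_i(z)\rho_z(x_i)}{2\Omega}\,\omega_n(dz),\\
W_t=\sum_n\Big(d(\phi_n)-t\sum_iV_i^n\phi_n(x_i^n+1)-nS_n(\phi_n-c^n)\Big).
\end{gather*}
Proposition \ref{flow} applies with $a_m(i)=(d_i-mv_i)\phi_m(x_i)+mv_ic_i^m$. By Lemma \ref{mom} and the Markov property, $a_m$ has conditional mean zero given the levels $m,\dots,N$. These levels determine $M_{m,n}$, the norm on level $n$, and all $a_{m'}M_{m',n}$ with $m'>m$. So the terms of $\sum_{m}a_mM_{m,n}$ are orthogonal.

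We estimate the two parts of $a_m$ separately. For the first, apply the inequality of Lemma \ref{mom} conditionally on the levels $m,\dots,N$, and then Lemma \ref{nash}:
\[
\E\big\|((d-mv)\phi_m)M_{m,n}\big\|^2\le\frac1\theta\,\E\sum_ix_i\phi_m(x_i)^2d_i\|M_{m,n}(i,\cdot)\|^2\lesssim\frac{LR^{-3}}{n-m+1}.
\]
For the second, use $\max_i|\chi_i(z)|=O_*(|\eta|^{-1/2})$ and $\int|\eta|^{-1/2}d|\omega_m|\le CR^{-3/2}$. Minkowski's inequality and the second bound of Lemma \ref{nash} then give the same estimate. Only $O(R)$ levels $m$ contribute, so
\begin{equation}\label{BG}
\|W_t/t\|_{-1}^2\lesssim R^{-2}.
\end{equation}

\emph{Cancellation of the linear terms.} Integrate \eqref{lin1} against $n\omega_n$ and sum over $n$. The terms $O_*(\eta^{-2})$ contribute $\lesssim L\cdot R\cdot R^{-3}$ in $L^2$. The terms $\mathfrak m(\eta^{-3/2})$ contribute $\lesssim L\cdot R^{1/2}\cdot R^{-5/2}$, by orthogonality. Since $zs_n=n+\sum_ix_i\rho_z(x_i)$, the main terms are, up to constants,
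\[
\sum_n\Big(\sum_ix_i^n\phi_n(x_i^n)-n\int\phi_n(x)\big(h(x,n,t)-h(x,n-1,t)\big)dx\Big).
\]
After integration and summation by parts, we find that
\[
tQ_t+W_t=\cst+\sum_n\int\big(t\partial_t\psi_t+\partial_x(x\phi_n)+(n+1)\phi_{n+1}-n\phi_n\big)H\,dx,
\]
up to an error of $L^2$ norm $\lesssim LR^{-2}$. By \eqref{Y},
\[
t\partial_t\psi_t+\partial_x(x\psi_t)+\partial_n(n\psi_t)=0.
\]
So the $k$-th derivative in $x$ of the coefficient of $H$ is $O(LR^{-4-k})$. By \eqref{HU}, the sum has $L^2$ norm $\lesssim LR^{-2}$.

Lemma \ref{KV} and \eqref{BG} now give $\|Y_{t_1}-Y_{t_0}\|_2\lesssim\sqrt T/R+T/R^2$, as required. The bound is uniform when $f$ ranges over a bounded subset of $C_c^\infty(\mathbb R^2)$. \qed

\subsection{Proof of Theorem \ref{T1}}
Let $P(\psi,n,t)=\int\psi(u)H(uL,n,t)\,du$. By \eqref{st3}, $U_n-U_{n-1}=\mathfrak m(\eta^{-1/2})+O_*(\eta^{-1})$. Using \eqref{HU} on the scale $L$, we get for $|n-n'|=o(L)$ that
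\begin{equation}\label{cont}
\|P(\psi,n,t)-P(\psi,n',t)\|_2\lesssim(|n-n'|/L)^{1/2}.
\end{equation}
Take $R=L^{9/10}$ and $\alpha\in C_c^\infty(\mathbb R)$ with $\int\alpha=1$. By \eqref{cont}, $P(\psi,\lfloor\nu L\rfloor,\tau L)$ differs by $o(1)$ in $L^2$ from
\[
\sum_nR^{-1}\alpha\big((n-\nu L)/R\big)P(\psi,n,\tau L).
\]
A partition of unity in $x$ writes this as $R/L$ times a sum of $O(L/R)$ variables of the form \eqref{Y}. Transport each of them from time $\tau L$ to time $\tau L/\nu$, taking $t_0$ to be the earlier of the two times. By Theorem \ref{T2}(a), the total error is $\lesssim\sqrt L/R$. The result is an average over levels within $O(R)$ of $L$. A second use of \eqref{cont} gives
\[
\big\|P(\psi,\lfloor\nu L\rfloor,\tau L)-P\big(\nu\psi(\nu\,\cdot),L,\tau L/\nu\big)\big\|_2\to0.
\]
This moves all the variables to level $L$, where Proposition \ref{CLT} applies. The covariance \eqref{GFF} is unchanged, because $\Omega$ is constant on rays. \qed

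\section{The diffusive time scale}\label{s4}
Both remaining parts of Theorem \ref{T2} combine \eqref{Sminus} with the identity \eqref{energy}.

\subsection{Proof of Theorem \ref{T2}(b)}
Fix $t\in[t_0,t_1]$, and let $\phi_n\ge0$ be as in Section \ref{s34}. Choose $E$, $m$ and $c>0$ such that $\phi_n(x)\ge cR^{-2}$ whenever $|x-E|\le2cR$ and $|n-m|\le2cR$. Put
\[
\tilde Y_t=-\Im\sum_{|n-m|\le cR}S_n(\rho_{E+iR}).
\]
Orthogonality and Proposition \ref{LL} give $\|\tilde Y_t\|_2\lesssim1$, and \eqref{Sminus} gives $\|\tilde Y_t\|_{-1}\lesssim R$. By \eqref{stein} and repeated use of Proposition \ref{coup},
\[
\E[Y_t\tilde Y_t]=\sum_{|n-m|\le cR}\E\sum_i\frac{R\,v_i}{(x_i^n-E)^2+R^2}\sum_{n'\ge n}\sum_{i'}M_{n,n'}(i,i')\phi_{n'}(x_{i'}^{n'}).
\]
All terms are nonnegative. On $\cE$, a walk that starts within $cR$ of $E$ stays within $2cR$ of $E$ for $RL^{-5\eps}$ steps with probability at least $1/2$, by \eqref{step} and Markov's inequality. With Lemma \ref{reg}(1) this gives $\E[Y_t\tilde Y_t]\ge c'L^{-5\eps}$ for every small $\eps$. In other words, $\E[Y_t\tilde Y_t]\gtrsim1$.

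Let $g_t=\E[Y_{t_1}\mid X(t)]$. If $t_1-t\le R^2L^{-\eps}$, part (a) gives $\|g_t-Y_t\|_2\lesssim L^{-\eps/2}$. For such $t$,
\[
1\lesssim\E[g_t\tilde Y_t]\lesssim R\,D_t(g_t)^{1/2}.
\]
By \eqref{energy}, $\E\Var(Y_{t_1}\mid X(t_0))\gtrsim R^{-2}\min(T,R^2L^{-\eps})$. Since $\eps$ is arbitrary, (b) follows. \qed

\subsection{Proof of Theorem \ref{T2}(c)}
Fix $t\in[t_0,t_1]$ and let $k=R^{1/2}T^{1/4}$, so that $R\le k\le C\sqrt L$. Let $n_*$ be the level $\lceil k\rceil$ below the lowest level in the support of $\psi_t$. Write $Y_t=-\sum_n\int U_n\,d\omega_n$, where $\omega_n$ now represents $\psi_t(\cdot,n)$.

Starting from $z_n=z$ with $\eta\ge\sqrt R$, define $z_{m-1}=z_m-\sigma(z_m,m,t)$. Since $-\Im\sigma\asymp1$, we have $\Im z_m\asymp\eta+n-m$. Iterating \eqref{lin2} and using orthogonality gives
\[
\Big\|U_n(z)-U_{n_*}(z_{n_*})+\sum_{n_*<m\le n}S_m(\rho_{z_m})\Big\|_2\lesssim\eta^{-1/2}.
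\]
The function $\sigma$ varies by $O(k/L)$ in this region. So all endpoints $z_{n_*}$ lie within $O(R)$ of one point $z_*$, and have imaginary part of order $k$. Proposition \ref{LL} gives $\|U_{n_*}(z_{n_*})-U_{n_*}(z_*)\|_2\le CR/k$.

The measure $\sum_n\omega_n$ has bounded total variation. By Green's formula, its mass on $\mathbb H$ is a constant multiple of $\sum_n\int\psi_t\,dx$, which is $O(1/R)$ because $\int f=0$. The lower half-plane contributes the complex conjugate. Using \eqref{Sminus} on $O(k)$ levels, we conclude that $Y_t=Y_t'+Y_t''$ with
\[
\|Y_t'\|_{-1}\lesssim k,\qquad\|Y_t''\|_2\lesssim R/k+R^{-1/2}.
\]
We may assume that $F$ is bounded. With $g_t=\E[F\mid X(t)]$ we get
\[
|\E[FY_t]|\lesssim kD_t(g_t)^{1/2}+R/k+R^{-1/2}.
\]
By \eqref{energy}, the time average of $D_t(g_t)^{1/2}$ is at most $T^{-1/2}$. Finally, $kT^{-1/2}=R/k=(R^2/T)^{1/4}$. \qed

\section{Asymptotic results for Jack measures}\label{s5}
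It remains to prove the statements of Section \ref{s31}. They use only Section \ref{s2}.

\subsection{Nekrasov's equations and the proof of Proposition \ref{LL}}
Suppose that $\Phi(\lambda)$ has all moments and that $\E[F\Phi]=\E\sum_ic_i\nabla_iF$ for all $F$ of polynomial growth. Suppose also that for some $a\le1$, and with $i$ ranging over the indices where $c_i\neq0$,
\begin{equation}\label{self}
\max_i|\nabla_i\Phi|\le a(1+|\Phi|),\qquad\sum_i|c_i\nabla_i\Phi|\le a^2(1+|\Phi|)^2.
\end{equation}
Take $F=\Phi^{p-1}\bar\Phi^p$. By H\"older's inequality, $u=\|\Phi\|_{2p}$ satisfies $u^{2p}\le C_pa^2(1+u)^2(u+a)^{2p-2}$. Hence $u\le C_p'a$ once $a$ is small in terms of $p$. We apply this twice.

\emph{One row.} Let $\eta$ exceed a large constant, and put
\[
\Phi=\frac{d(\rho_z)-t\,r(\rho_{z-1})}L=\frac{z-\theta n-zK_n-\theta t(G(z-1)-1)}{\theta L}.
\]
By \eqref{b1} the required identity holds with $c_i=d_i\rho_z(x_i)/L$. The particles are at least $\theta$ apart, so $\sum_i|\rho_z(x_i)|^2\le C/\eta$. It follows that $K_nG$ and $G(z-1)/G$ are $1+O(1/\eta)$.

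We have $|G|+|K_n|\le C(1+|\Phi|)$. Indeed, if $\eta\asymp L$, both are bounded. Otherwise $|z|\asymp t\asymp L$, and at most one of the two is large. Moreover,
\[
|\nabla_i\Phi|\le C(|G|+|K_n|)|\rho_z(x_i)|^2,\qquad\sum_id_i|\rho_z(x_i)|^2=\frac{|\Im d(\rho_z)|}\eta\le\frac{CL(1+|K_n|)}\eta.
\]
So \eqref{self} holds with $a=C/\eta$, and $\|\Phi\|_p\le C_p/\eta$ for $\eta\ge C_p$.

By \eqref{Omega},
\[
z-\theta n-z/G-\theta t(G-1)=-(G-\zeta)(\theta tG-z/\zeta)/G.
\]
The left side is $O(L|\Phi|+L/\eta)$. We have $\Im G\le0$, while $\Im(z/\zeta)\ge cL$ by \eqref{zeta}. So $|\theta tG-z/\zeta|\ge cL(1+|G|)$, and
\[
|G-\zeta|+|G^{-1}-\zeta^{-1}|\le C(|\Phi|+1/\eta).
\]
This gives the estimates for $G$ and $K_n$. The intervals $(x_i-\theta,x_i)$ are disjoint, so $\sum_i\log(1+\theta\rho_z(x_i))$ is the principal logarithm of $G$. It equals $\theta s_n+O(1/\eta)$, which gives the estimate for $s_n$. For $\eta<C_p$, use the deterministic bound $|s_n(z)-s_n(\Re z+iC_p)|\le C/\eta$.

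\emph{Two rows.} Let $\eta\ge L^\delta$ and condition on $\mu$. Outside a negligible event, $K_{n-1}=\zeta^{-1}+o(1)$. Take $\Phi=S_n(\rho_z)$ and $c_i=v_i\rho_z(x_i)$, using \eqref{stein}. Interlacing gives $|Z'/Z|\le C/\eta$, so
\[
\Phi+1=Z\cdot\big(zK_{n-1}-\theta t+O(L/\eta)\big).
\]
By \eqref{zeta}, $L|Z|\le C(1+|\Phi|)$. Also $|\nabla_i\Phi|\le CL|Z||\rho_z(x_i)|$ and $\sum_iv_i|\rho_z(x_i)|^2\le CL|Z|/\eta$. So \eqref{self} holds with $a=C\eta^{-1/2}$, and $\Phi=O_*(\eta^{-1/2})$.

Finally, $(1+\xi)^{-1}=Z\cdot(zK_{n-1}-\theta t)=1+O_*(\eta^{-1/2})$. The variable $1+\xi$ is polynomially bounded, because $|A/B|\le(|z|+x_1)^2/\eta$ by interlacing and $\Im(zK_{n-1})\ge\eta$ by \eqref{pf}. Hence $\xi=O_*(\eta^{-1/2})$. \qed

\subsection{Proof of Lemma \ref{reg}}
Apply Proposition \ref{LL} and a union bound to the points $z\in\mathbb Z+i\mathbb Z$ with $\Re z$ in the bulk and $L^{\eps/2}\le\eta\le L$. Outside a negligible event, up to factors $1+o(1)$,
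\[
d(\rho_z)=nv(\rho_z)=-t\Omega,\qquad A/B=-\theta n/\Omega,\qquad K_{n-1}=1/\zeta.
\]
These estimates extend to all such $z$, because the logarithmic derivatives are $O(1/\eta)$. Also $-\Im b(\rho_z)=\Im(A/B)-\eta=\theta t\Im\Omega+o(L)$.

(1) For each of the measures $\kappa=d/L$, $v$ and $b/L$, the function $p(\eta)=-\Im\kappa(\rho_{E+i\eta})$ satisfies $p\asymp1$ in this range. The upper bounds follow by taking $\eta=r$. For the lower bound, use $p(\eta)\le\kappa(I)/\eta+2(\eta/r)p(r)$, with $\eta$ a small multiple of $r$.

(2) Let $F$ be a ratio of polynomials with real interlacing zeros, and let $u\in\mathbb R$ be at distance at least $\min(1,\theta)$ from the zeros of the denominator. Then $|F(u)|\le C\eta^2|F(u+i\eta)|$ for $\eta\ge1$. Indeed, $|u-x|/|u+i\eta-x|$ is at most $1$ and increases with $|u-x|$, and on each side of $u$ every pole but the nearest can be paired with a closer zero. Now
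\[
\frac{d_i}{v_i}=\frac1\theta\Big|\frac{A(x_i-\theta)}{B(x_i-\theta)}\Big|,\qquad\frac{d_j(\mu)}{b_j}=\frac{y_j}\theta\Big|\frac{B(y_j-\theta)}{A(y_j)}\Big|.
\]
If $v_i>0$, then $x_i-\theta$ is at the required distance from all $y_l$. If $b_j>0$, then $y_j$ is at the required distance from all $x_k$ and all $y_l+\theta$. Taking $\eta=L^\eps$ gives (2).

(3) Suppose that $\lambda_i^m=a$ on $k$ consecutive levels $m$, with $x_i^m$ in the bulk. By (1), each of these levels has an index $i'$ with $v_{i'}>0$ and $|x_{i'}^m-x_i^m|\le L^\eps$. The cell $(i',\lambda_{i'}^m)$ belongs to $\lambda^m$ but not to $\lambda^{m-1}$, so these $k$ cells are distinct. They satisfy $|\lambda_{i'}^m-a|+\theta|i'-i|\le L^\eps$. Hence $k\le CL^{2\eps}$. \qed

\subsection{One row analysis and the proof of Proposition \ref{CLT}}\label{s53}
We use the method of characteristics, as in \cite{H1}. Fix $n\asymp L$ and $\Omega\in\mathbb H$, and let $z_t=\theta(1-\Omega)(t-n/\Omega)$. Then $\dot z_t=\theta\zeta$ and $\Im z_t$ decreases. Consider the times for which $\Im z_t\ge cL$. Under the one-level dynamics, the drift of $\log A_n(z_t)$ is
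\[
\theta\zeta s_n(z_t)+\sum_ir_i\log(1-\rho_{z_t}(x_i))=\theta\zeta s_n(z_t)-\int_0^1\big(G(z_t-u)-1\big)du.
\]
By Proposition \ref{LL}, $G(z_t-u)=\exp\int_0^\theta s_n(z_t-u+u')\,du'=\cst+\theta\zeta s_n(z_t)+O_*(L^{-2})$. So the drift is $\cst+O_*(L^{-2})$.

It follows that $U_n(z_t)$ is a martingale up to an error $O_*(L^{-1})$. The jumps of this martingale are $O(1/L)$ and occur at rate $\theta n$, so $\|U_n(z_t)\|_2\le C$. Integrating $\|U_n'\|_2\le C/\eta$ along a vertical line gives the first claim of Proposition \ref{CLT}.

Let $z_t'$ be a second such curve, with parameter $\Omega'$ in either half-plane. Up to $o(1)$ in probability, the predictable covariation of the two martingales at time $t$ is
\[
\int_0^tr(\rho_{z_s}\rho_{z_s'})\,ds=-\int_0^t\frac{G(z_s)-G(z_s')}{z_s-z_s'}\,ds=-\frac1\theta\log\Big(1-\frac tn\Omega\Omega'\Big).
\]
Take $n=L$. By the martingale central limit theorem, the variables $U_L(Lz)$ at times $\tau L$ have jointly Gaussian limits, with covariance
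\[
-\theta^{-1}\log\big(1-\min(\tau,\tau')\Omega\Omega'\big).
\]
The bounds on $U_n$ and $U_n'$ allow us to approximate the integral in \eqref{HU} by finite sums, uniformly in $L$. So the variables in Theorem \ref{T1} also have jointly Gaussian limits.

By Green's formula, integrating against $-\omega$ amounts to integrating $\psi$ against the jump across $\mathbb R$, divided by $2\pi i$. For $\tau\le\tau'$ and real points of the liquid region we have $\tau=|\Omega|^{-2}$. The covariance kernel is therefore
\[
\frac1{2\pi^2\theta}\log\left|\frac{1-\tau\Omega\Omega'}{1-\tau\Omega\overline{\Omega'}}\right|=\frac1{2\pi^2\theta}\log\left|\frac{\Omega-\overline{\Omega'}}{\Omega-\Omega'}\right|,
\]
which is the kernel in \eqref{GFF}. \qed

\end{document}
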